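\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=30mm]{geometry}

\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\bK{\mathbb{K}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cK{\mathcal{K}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cW{\mathcal{W}}
\newcommand\rH{\mathrm{H}}
\newcommand\Db{\mathrm{D}^b_{\mathrm{coh}}}
\newcommand\op{\mathrm{op}}
\newcommand\cl{\mathrm{cl}}
\newcommand\brh{[[\hbar]]}
\newcommand\half{\tfrac12}
\newcommand\sca[1]{\langle #1\rangle}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\td{td}
\DeclareMathOperator\at{at}
\DeclareMathOperator\Per{Per}
\DeclareMathOperator\Pf{Pf}
\DeclareMathOperator\SL{SL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
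\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{examples}[theorem]{Examples}

\begin{document}

\title{Quantum Langlands duality for complex integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fourier--Mukai transform exchanges the level $\kappa$ deformation quantisation of any polarised Lagrangian torus fibration with a Lagrangian section and the level $-1/\kappa$ quantisation of the dual fibration, to all orders in $\hbar$. The fibration need not be algebraic or conical, or come from a reductive group. The main step is a formula for the action of a quantised Fourier--Mukai kernel on periods, valid for non-compact symplectic manifolds. It also computes the dual across singular fibres when the classical duality extends there. For principal polarisations, we obtain derived equivalences between quantisations whose parameters lie in one orbit of $\SL_2(\Z)$.
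\end{abstract}

\maketitle

\section*{Introduction}

A Fourier--Mukai equivalence between complex manifolds $X$ and $Y$ carries non-commutative deformations of $X$ to non-commutative deformations of $Y$. Toda \cite{Toda} described this to first order for projective varieties, and Ben-Bassat, Block and Pantev \cite{BBP} found the dual of a Moyal quantisation of a complex torus to all orders. Arinkin, Block and Pantev \cite{ABP} then proved that when the kernel is a sheaf, every algebroid quantisation of $X$ has a unique dual on $Y$. Their proof is by obstruction theory, and it leaves the problem of saying what the dual is.

This problem is of particular interest for integrable systems, where its study goes back to Arinkin's thesis \cite{Ar1}. The Hitchin systems of Langlands dual groups are generically dual torus fibrations \cite{DP}, and the quantum geometric Langlands conjecture \cite{Sto,Kap} deforms this duality to one exchanging twisted differential operators of levels $\kappa$ and $-1/\kappa$. The abelian case is due to Polishchuk and Rothstein \cite{PR}, and a generic version in characteristic $p$ to Travkin \cite{Tra}. A proof at irrational level is announced in \cite{OA}. All of these results concern cotangent bundles. A general integrable system is not contained in a cotangent bundle, and has no scaling action to limit the possible higher order corrections. We show that the rule $\kappa\mapsto-1/\kappa$ nevertheless holds exactly.

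Let $(X,\omega)\to B$ be a smooth holomorphic Lagrangian torus fibration with a Lagrangian section and a polarisation $\theta$, which may be indefinite. The dual fibration $Y\to B$ inherits a symplectic form $\omega^\vee$ and a class $\theta^\vee$. There is a canonical quantisation $\cW_X$, and its twist $\cW_X^{\kappa\theta}$ is the quantisation of level $\kappa\in\C$. For every $\kappa\ne0$, Theorem \ref{mainthm} deforms the Fourier--Mukai transform to an equivalence
\[
\Db\bigl(\cW_X^{\kappa\theta}\bigr)\simeq\Db\bigl(\cW_Y^{-\theta^\vee/\kappa+\frac12c_1(K_B)}\sca{-\kappa}\bigr),
\]
where $\sca{\mu}$ denotes the substitution of $\mu\hbar$ for $\hbar$. The term $\half c_1(K_B)$ can be dropped when $K_B$ has a square root. More generally, Theorem \ref{gaussthm} decides for \emph{every} quantisation of $(X,\omega)$ whether its dual is symplectic, and if so gives the period of the dual in closed form.

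A symplectic quantisation $\cA$ is determined, as an algebroid, by its symplectic form and its period $\Per(\cA)$, a Laurent series of classes in $\rH^2$. We compute the dual period from Theorem \ref{rulethm}. This says that if a kernel quantises to a bimodule over symplectic quantisations $\cA$ and $\cB$, then its classical cohomological transform satisfies
\[
\Phi^{\rH}\bigl(e^{\Per(\cA)}\bigr)\in\C((\hbar))\cdot e^{\Per(\cB)}.
\]
It is the counterpart of the rule for pure spinors in T-duality \cite{CG}. For the Poincar\'e bundle, the left-hand side is a Gaussian integral. Cohomology does not see the dual symplectic form itself, which is exact locally on $B$. We recover that form from a first order calculation and a symmetry reversing the sign of $\hbar$.

Theorem \ref{rulethm} rests on a degree bound which follows from the index theorem of Bressler, Nest and Tsygan \cite{BNT0,BNT}. Such bounds were brought out by Baranovsky \cite{Bar} and by Baranovsky and Ginzburg. Maulik, Shen and Yin \cite{MSY} have applied them to quantised convolution kernels on Lagrangian fibrations, in order to construct multiplicative decompositions of cohomology. Here we apply the bound to the Fourier--Mukai kernel itself, whose support is not Lagrangian, and read it as an equation for the unknown period.

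All our results are formal in $\hbar$. For Hitchin systems they are statements about microlocal categories, and do not give the conjecture for $\mathcal D$-modules on the stack of bundles. For non-formal duality on a single torus, see \cite{AB}.

Section \ref{persn} fixes conventions for periods and twists, and extends the degree bound from sheaves of algebras to algebroids by passing to a Stein manifold. Section \ref{fmsn} recalls dual quantisations and proves the transformation rule.

Section \ref{intsn} contains the duality theorem for integrable systems, together with the case of level zero, where the dual is commutative. In Section \ref{conssn} we derive the modular equivalences and treat singular fibres.

\tableofcontents

\section{Quantisations and their periods}\label{persn}

Manifolds are connected and second countable, and we write $\bK=\C((\hbar))$. The material of \S\S\ref{algsn}--\ref{twistsn} is known in substance \cite{Del,BGNT,BR}. We include it because we need a single normalisation of the period which is compatible with both twisting and the index theorem.

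\subsection{Algebroid quantisations}\label{algsn}

\begin{definition}
A \emph{quantisation} $\cA$ of a complex manifold $M$ is a DQ-algebroid \cite{KS} with a trivialisation of its reduction modulo $\hbar$. This is a $\star$-quantisation in the sense of \cite{ABP}. On a fine enough cover $\{U_i\}$, it is presented by
\begin{enumerate}
\item sheaves of algebras $\cA_i=(\cO_{U_i}\brh,\star_i)$ with bidifferential star products,
\item isomorphisms $g_{ij}\colon\cA_j\to\cA_i$ equal to the identity modulo $\hbar$,
\item units $a_{ijk}\in1+\hbar\cA_i$ with $g_{ij}g_{jk}=\Ad(a_{ijk})g_{ik}$ and $a_{ijk}a_{ikl}=g_{ij}(a_{jkl})a_{ijl}$.
\end{enumerate}
It is \emph{symplectic} if the Poisson bracket $\{u,v\}=\hbar^{-1}[u,v]\bmod\hbar$ is non-degenerate.
\end{definition}

Isomorphisms of quantisations, written $\cong$, respect the trivialisations. We write $\cA^{\op}$ for the opposite quantisation and $\boxtimes$ for the external product. For $\mu\in\C^\times$, we write $\cA\sca\mu$ for the result of substituting $\mu\hbar$ for $\hbar$ in a presentation.

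An $\cA$-module is a family of $\cA_i$-modules with $g_{ij}$-linear transition isomorphisms, satisfying the cocycle condition up to $a_{ijk}$. An object $\cK\in\Db(\cA)$ has a reduction $\cK_0=\cK\otimes^{\mathbf L}_{\C\brh}\C$ in $\Db(\cO_M)$. By \cite[Ch.~1]{KS}, $\cK$ is locally perfect and has the same support as $\cK_0$. It is an $\hbar$-flat module precisely when $\cK_0$ is a sheaf.

We use three standard local facts about symplectic star algebras. Two with the same bracket are locally isomorphic, by an isomorphism equal to the identity modulo $\hbar$. An automorphism equal to the identity modulo $\hbar$ is locally inner. The centre is $\C\brh$.

\subsection{The period}

Let $\cA$ be symplectic. The infinite jets of $\cA_i$ form a $C^\infty$ bundle of algebras $\cJ_i$, whose fibre is the formal Weyl algebra, with maximal ideal $\mathfrak m$. It has a flat connection $\nabla_i$ whose sheaf of horizontal sections is $\cA_i$. Fedosov's construction extends to this setting as follows.

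Choose smooth sections $b_{ij}$ of $1+\mathfrak m\subset\cJ_i$ such that
\begin{equation}\label{beq}
b_{ij}\,g_{ij}(b_{jk})\,a_{ijk}=b_{ik}.
\end{equation}
They exist by induction on the powers of $\mathfrak m$, using partitions of unity. The maps $\Ad(b_{ij})g_{ij}$ glue the $\cJ_i$ to a bundle $\cJ$, on which
\[
\nabla_j=\nabla_i+\ad\beta_{ij},\qquad\beta_{ij}=b_{ij}\nabla_i(b_{ij}^{-1}).
\]
As $a_{ijk}$ is horizontal, $\beta$ is an additive cocycle.

Reduce the structure group of $\cJ$ to the linear symplectic group, and choose a connection $\nabla^0$ for the reduction. Regard its curvature $R$ as a form with values in $\hbar^{-1}\cJ$, by means of quadratic Hamiltonians. Then $\nabla_i=\nabla^0+\ad\gamma_i$ for some $1$-forms $\gamma_i$ with values in $\hbar^{-1}\cJ$. The cocycle $\gamma_j-\gamma_i-\beta_{ij}$ is central, so we may adjust the $\gamma_i$ to make it zero. The central closed $2$-forms
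\[
F=R+\nabla^0\gamma_i+\half[\gamma_i,\gamma_i]
\]
now agree on overlaps, because $\nabla_i\beta_{ij}+\half[\beta_{ij},\beta_{ij}]=0$.

Every obstruction met here lies in the cohomology of a fine sheaf. Any two systems of choices therefore extend to one over $M\times[0,1]$, and the class $[F]$ depends only on $\cA$. For a sheaf of algebras we can take $b_{ij}=1$, and we recover the characteristic class used in \cite{BNT}.

\begin{definition}\label{perdef}
The \emph{period} of $\cA$ is $\Per(\cA)=\pm[F]/2\pi i$, with the universal sign fixed in Theorem \ref{bntthm}. It has the form
\[
\Per(\cA)=\hbar^{-1}[\omega]+\Per_0(\cA)+\hbar\Per_1(\cA)+\cdots,
\]
where $\omega$ is a universal non-zero multiple of the inverse of the bracket. We call $\omega$ the symplectic form of $\cA$.
\end{definition}

Directly from the construction, periods commute with pullback along local biholomorphisms, and
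\begin{gather*}
\Per(\cA\boxtimes\cB)=\Per(\cA)+\Per(\cB),\qquad\Per(\cA^{\op})=-\Per(\cA),\\
\Per(\cA\sca\mu)(\hbar)=\Per(\cA)(\mu\hbar).
\end{gather*}
Here and below we omit pullbacks along projections.

\subsection{Twists}\label{twistsn}

Consider the hypercohomology group
\[
T(M)=\mathbb H^2(M,\C\brh\to\cO_M)\cong\rH^1(M,\Omega^1_{\cl})\oplus\hbar\rH^2(M,\C)\brh,
\]
and write $[c]\in\rH^2(M,\C)\brh$ for the image of $c\in T(M)$. A line bundle $L$ has a class $c_1(L)\in\rH^1(M,\Omega^1_{\cl})$ lifting its topological Chern class. The kernel of $c\mapsto[c]$ is the image of $\rH^1(M,\cO)$.

\begin{definition}\label{twistdef}
Given $c\in T(M)$, represent $\pm2\pi i\,c$ by a cocycle $z_{ijk}\in\C\brh$ and functions $f_{ij}$ with $f_{ij}+f_{jk}-f_{ik}\equiv z_{ijk}\bmod\hbar$. Lift $e^{f_{ij}}$ to units $u_{ij}\in\cA_i$. The \emph{twist} $\cA^c$ is presented by the algebras $\cA_i$ with
\[
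g'_{ij}=\Ad(u_{ij})g_{ij},\qquad a'_{ijk}=e^{-z_{ijk}}u_{ij}\,g_{ij}(u_{jk})\,a_{ijk}\,u_{ik}^{-1}.
\]
The universal sign is chosen so that part (1) of the next lemma holds.
\end{definition}

\begin{lemma}\label{twistlemma}
Let $\cA$ be a symplectic quantisation of $M$.
\begin{enumerate}
\item We have $\Per(\cA^c)=\Per(\cA)+[c]$.
\item Every quantisation with the same symplectic form as $\cA$ is isomorphic to $\cA^c$ for a unique $c\in T(M)$.
\item The algebroids $\cA$ and $\cA^{c_1(L)}$ are equivalent. The induced functor on modules reduces to tensoring with $L^{\pm1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose smooth $\C\brh$-valued functions $\psi_{ij}\equiv f_{ij}\bmod\hbar$ with \v Cech coboundary $z$. The sections $b'_{ij}=e^{\psi_{ij}}b_{ij}u_{ij}^{-1}$ lie in $1+\mathfrak m$ and satisfy \eqref{beq} for $\cA^c$. They define the same bundle $\cJ$, with $\beta'_{ij}=\beta_{ij}-d\psi_{ij}$. We may thus take $\gamma_i'=\gamma_i+\alpha_i$, for scalar $1$-forms with $\alpha_i-\alpha_j=d\psi_{ij}$. Then $F'-F=d\alpha_i$, which up to a universal sign is the de Rham representative of $z$.

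(2) By the local facts in \S\ref{algsn}, the second quantisation can be presented with the same $\cA_i$ and with $g'_{ij}=\Ad(u_{ij})g_{ij}$. After refining the cover, we may write $u_{ij}\equiv e^{f_{ij}}\bmod\hbar$. The elements $a'_{ijk}$ and $u_{ij}g_{ij}(u_{jk})a_{ijk}u_{ik}^{-1}$ induce the same inner automorphism, so differ by a central unit $e^{-z_{ijk}}$. There is a unique choice of logarithm with $z_{ijk}\equiv f_{ij}+f_{jk}-f_{ik}$, and $z$ is then a cocycle. Changing the local isomorphisms, the $u_{ij}$ or the logarithms $f_{ij}$ changes $(z,f)$ by a coboundary, which gives uniqueness.

(3) In this case we can take $z_{ijk}\in2\pi i\Z$, so that $e^{-z_{ijk}}=1$. The equivalence multiplies the transition maps of a module by the $u_{ij}$.
\end{proof}

\subsection{A degree bound}

For $E\in\Db(\cO_M)$ supported on a closed analytic set $Z$, let
\[
v(E)=\ch_Z(E)\sqrt{\td(T_M)}\in\rH^*_Z(M,\C)
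\]
be its Mukai vector with supports. We quote the following form of the index theorem.

\begin{theorem}[Bressler--Nest--Tsygan]\label{bntthm}
Let $\cA$ be a symplectic quantisation of $M$ given by a sheaf of algebras, and let $\cK\in\Db(\cA)$ be supported on $Z$. For the appropriate sign in Definition \ref{perdef}, the class
\[
v(\cK_0)\,e^{-\Per(\cA)}\in\rH^*_Z(M,\bK)
\]
has no components of degree greater than $m=\dim_\C M$.
\end{theorem}

To match this with the sources, recall that the Chern character of $\cK$ lies in negative cyclic homology with supports \cite[I, Theorem 2.1.1]{BNT}. The trace density maps the negative cyclic complex to $\bK_M[m][[u]]$, with $u$ of degree $2$. It therefore sends the Chern character into $\bigoplus_{j\ge0}\rH_Z^{m-2j}(M,\bK)$. By \cite[Theorem 6.1.1]{BNT0}, proved in \cite{BNT}, the image is the product of $\ch_Z(\cK_0)$, the class $\hat A=\sqrt{\td(T_M)}$ and the exponential of the characteristic class. Passing to topological Chern classes divides the component of degree $2k$ by $(\pm2\pi i)^k$. Compare \cite{Bar} and \cite[\S3]{MSY}.

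\begin{proposition}\label{boundprop}
The conclusion of Theorem \ref{bntthm} holds for every symplectic quantisation $\cA$.
\end{proposition}

\begin{proof}
Let $N$ be the complex conjugate of $M$. Let $\cE$ be the sheaf of algebras of formal $\hbar$-microdifferential operators on $T^*N$, and consider the coherent $\cE$-module $\cO_N\brh$ on the zero section. The class $v(\cO_N)e^{-\Per(\cE)}$ has as its lowest term the Thom class $\tau\in\rH^{2m}_N(T^*N)$. By Theorem \ref{bntthm}, it equals $\tau$.

The manifold $M\times N$ is a complexification of its diagonal, so by \cite{Gra} the diagonal has a Stein neighbourhood $U'$. The preimage $U\subset M\times T^*N$ of $U'$ is a vector bundle over $U'$, and is again Stein. Since $\rH^2(U,\cO)=0$, we can remove the units $a_{ijk}$ of $(\cA\boxtimes\cE)|_U$ order by order on a Stein cover. This quantisation is thus given by a sheaf of algebras.

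Put $\xi=v(\cK_0)e^{-\Per(\cA)}$, and apply Theorem \ref{bntthm} to $(\cK\boxtimes\cO_N\brh)|_U$. We find that $(\xi\times\tau)|_U$ vanishes in degrees greater than $3m$. By the Thom isomorphism, the pullback of $\xi$ to $\rH^*_{(Z\times N)\cap U'}(U',\bK)$ vanishes in degrees greater than $m$. Restricting to the diagonal gives the same conclusion for $\xi$.
\end{proof}

\section{Periods and Fourier--Mukai transforms}\label{fmsn}

\subsection{Dual quantisations}

\begin{definition}
An \emph{invertible kernel} is a coherent sheaf $\cP$ on $Y\times X$, with support proper over both factors, which has an inverse for convolution given by a shift of such a sheaf on $X\times Y$.
\end{definition}

The following is a case of \cite[Theorem A]{ABP}. It holds over $\C\brh$ by passage to the limit, as explained in \cite[\S1.1]{ABP}. The limiting module is coherent by \cite[Theorem 1.3.6]{KS}.

\begin{theorem}[Arinkin--Block--Pantev]\label{abpthm}
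Let $\cP$ be an invertible kernel and $\cA$ a quantisation of $X$. There are a quantisation $\cB$ of $Y$ and an $\hbar$-flat coherent $\cB\boxtimes\cA^{\op}$-module $\cK$ with $\cK_0\cong\cP$. The pair $(\cB,\cK)$ is unique up to isomorphism.
\end{theorem}

We call $\cB$ the \emph{dual} of $\cA$. The corresponding derived equivalence is proved in \cite{ABP} over Artinian rings, so we give an argument over $\C\brh$.

\begin{lemma}\label{equivlemma}
Convolution with $\cK$ is an equivalence $\Db(\cA)\to\Db(\cB)$.
\end{lemma}

\begin{proof}
Under our properness assumptions, convolution preserves coherence, is associative and commutes with reduction modulo $\hbar$ \cite[\S\S3.1--3.2]{KS}. Apply Theorem \ref{abpthm} to $\cB$ and the inverse of $\cP$. This gives a quantisation $\cA'$ of $X$ and a kernel $\cK'$ such that $\cK'\circ\cK$ reduces to $\cO_\Delta$.

Thus $\cK'\circ\cK$ is an $\hbar$-flat module. By flatness and completeness, a local lift of $1\in\cO_\Delta$ generates it freely over each of $\cA'$ and $\cA$. It is therefore an invertible bimodule, and induces an equivalence. Repeating the construction with $\cA'$ and $\cP$ gives $\cK''$ such that $\cK''\circ\cK'$ induces an equivalence. Hence $\cK'$ induces an equivalence, and so does $\cK$.
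\end{proof}

\subsection{The transformation rule}

\begin{theorem}\label{rulethm}
Let $\cA$ and $\cB$ be symplectic quantisations of manifolds $X$ and $Y$ of the same dimension. Let $\cK\in\Db(\cB\boxtimes\cA^{\op})$ have support proper over $Y$, and put $\Phi^{\rH}(\alpha)=p_{Y*}(v(\cK_0)\,p_X^*\alpha)$. Then for all $k$,
\[
\Phi^{\rH}\bigl(e^{\Per(\cA)}\rH^{\le k}(X,\bK)\bigr)\subset e^{\Per(\cB)}\rH^{\le k}(Y,\bK).
\]
In particular $w=\Phi^{\rH}(e^{\Per(\cA)})$ is a scalar multiple of $e^{\Per(\cB)}$. If its component $w_0$ of degree $0$ is non-zero, then $\Per(\cB)=w_2/w_0$.
\end{theorem}

\begin{proof}
Let $n=\dim_\C X$. By the projection formula, $e^{-\Per(\cB)}\circ\Phi^{\rH}\circ e^{\Per(\cA)}$ is the integral transform with kernel
\[
v(\cK_0)\,e^{-\Per(\cB\boxtimes\cA^{\op})}.
\]
By Proposition \ref{boundprop}, this class has degrees at most $2n$ in cohomology with supports in the support of $\cK$. The map $p_{Y*}$ is defined on that cohomology, and lowers degrees by $2n$. The transform thus does not raise degrees. The last assertions are the case $k=0$.
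\end{proof}

\section{Duality for integrable systems}\label{intsn}

\subsection{Lagrangian torus fibrations}

\begin{definition}
An \emph{integrable system} is a holomorphic symplectic manifold $(X,\omega)$ with a proper submersion $f\colon X\to B$ having connected Lagrangian fibres, together with a Lagrangian section. We put $d=\dim_\C B$.
\end{definition}

Hamiltonian flows identify $X$ with $T^*B/\Lambda$, for a local system of lattices $\Lambda$ consisting of closed $1$-forms. Multiplication by an integer $N\ne0$ satisfies $[N]^*\omega=N\omega$. Put $V=R^1f_*\C$. As a bundle of real tori, $X$ is flat, so local sections of $V$ define closed $1$-forms on $X$. The resulting subalgebra of forms $\Omega^*(B,\bigwedge^*V)$ computes the cohomology of $X$, giving
\begin{equation}\label{weights}
\rH^k(X,\C)=\bigoplus_q\rH^{k-q}\bigl(B,\textstyle\bigwedge^qV\bigr).
\end{equation}
The map $[N]^*$ acts as $N^q$ on the $q$th summand, which we call the part of \emph{weight} $q$.

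Let $Y=\mathrm{Pic}^0(X/B)$, and let $\cP$ be the normalised Poincar\'e bundle on $Z=Y\times_BX$. It is an invertible kernel, with inverse $\cP^{-1}\otimes K_{X/B}[d]$. This is Mukai's theorem \cite{Muk}; for the analytic and relative versions see \cite{BBP} and \cite[\S1.5]{MSY}.

The class $\ell=[c_1(\cP)]$ has weight $1$ in each factor, and identifies the first cohomology of the fibres of $Y$ with $V^*$. In dual local bases, $\ell=\sum e_ie_i^*$.

\begin{definition}
A \emph{polarisation} is a symmetric isogeny $\phi\colon X\to Y$ over $B$. No positivity is required. We set
\[
\theta=\half c_1\bigl((\phi,1)^*\cP\bigr)\in\rH^1(X,\Omega^1_{\cl}).
\]
Choose $N>0$ such that $N\phi^{-1}$ is an isogeny, and put $\theta^\vee=\frac1{2N}c_1((1,N\phi^{-1})^*\cP)$. Let $\omega^\vee$ be the symplectic form on $Y$ with $\phi^*\omega^\vee=\omega$.
\end{definition}

The form $\omega$ descends because torsion sections are given by closed $1$-forms. Thus $(Y,\omega^\vee)$ is again an integrable system. We have $\phi^*\theta^\vee=\theta$, and both classes are invariant under $[-1]$. Locally, there is an invertible antisymmetric matrix $\Theta$ with
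\begin{equation}\label{thetaeq}
\phi^*e^*=\Theta e,\qquad[\theta]=\half e^T\Theta e,
\end{equation}
where $e$ and $e^*$ denote the column vectors of basis elements.

\begin{examples}
The definition covers the Prym fibrations of Hitchin systems away from the discriminant, for which $Y$ is the fibration of the Langlands dual group \cite{DP}. It covers the Jacobians of the smooth curves in a complete linear system on a K3 surface. It also covers the systems of intermediate Jacobians of Calabi--Yau threefolds \cite{DM}, whose polarisations are indefinite and whose fibres are usually not algebraic.
\end{examples}

\subsection{The canonical quantisation}

Let $\cW$ be the sheaf on $T^*B$ of formal $\hbar$-microdifferential operators acting on half-forms. It is defined whether or not $K_B$ has a square root. In coordinates $b_k$ and $p_k=\hbar\partial/\partial b_k$, it is $\cO\brh$ with the product
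\[
u\star u'=\sum_I\frac{\hbar^{|I|}}{I!}\,\partial_p^Iu\;\partial_b^Iu'.
\]
A closed $1$-form $da$ acts on $\cW$ by $u\mapsto e^{-a/\hbar}ue^{a/\hbar}$, covering translation by $da$.

\begin{definition}
The \emph{canonical quantisation} $\cW_X$ is the descent of $\cW$ to $X=T^*B/\Lambda$. We scale this identification so that $\cW_X$ has symplectic form $\omega$. Given a polarisation, the quantisation of \emph{level} $\kappa\in\C$ is $\cW_X^{\kappa\theta}$.
\end{definition}

Note that $\cW_X$ is a sheaf of algebras containing $f^{-1}\cO_B$. In the next proof, an anti-involution reversing $\hbar$ fixes the one coefficient which scaling cannot detect. The same device selects the canonical quantisations of \cite{PS,Pri}.

\begin{lemma}\label{canlemma}
We have $([N]^*\cW_X)\sca N\cong\cW_X$ for all $N\ne0$, and $\Per(\cW_X)=[\omega]/\hbar$.
\end{lemma}

\begin{proof}
The substitution $u(b,p,\hbar)\mapsto u(b,Np,N\hbar)$ fixes $\cO_B$ and the operators $\partial/\partial b_k$. It is a globally defined ring homomorphism, and intertwines the actions of $da$ and $da/N$. This gives the isomorphism.

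It follows that $[N]^*\Per_k=N^{-k}\Per_k$. By \eqref{weights}, $\Per_k=0$ for $k>0$. Formal transposition of operators on half-forms, combined with $\hbar\mapsto-\hbar$, fixes $b_k$ and $p_k$ and commutes with the action of $\Lambda$. Hence $\cW_X^{\op}\cong\cW_X\sca{-1}$, and $\Per_0=-\Per_0$.
\end{proof}

By Lemma \ref{twistlemma}, every quantisation $\cA$ of $(X,\omega)$ has the form $\cW_X^c$. In particular, the restriction of $\Per_0(\cA)$ to a fibre $X_b$ has no $(0,2)$-component. We denote its $(1,1)$-component by $\eta_b$.

\subsection{The dual bracket}

For a function $t$ on an open subset of $B$, write $\xi_t=\{t,-\}_X$. This vector field is vertical.

\begin{lemma}\label{bracketlemma}
Let $\cA$ be a quantisation of $(X,\omega)$, and let $(\cB,\cK)$ be its dual. The Hamiltonian field $\rho_t=\{t,-\}_Y$ of $\cB$ is vertical. For $y\in Y_b$, the Kodaira--Spencer isomorphism $T_yY_b\cong\rH^1(X_b,\cO)$ takes $\rho_t(y)$ to $\pm2\pi i\,\iota_{\xi_t}\eta_b$, with a universal sign.

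In particular, if $\eta_b=\kappa\theta|_{X_b}$ then $\rho_t=\varepsilon\kappa\,d\phi(\xi_t)$ on $Y_b$, for a universal sign $\varepsilon$.
\end{lemma}

\begin{proof}
Shrink $B$ so that $t$ is defined everywhere, and present $\cA=\cW_X^c$ on a cover $\{U_i\}$ as in Definition \ref{twistdef}. Then $t$ lies in each $\cA_i$, and
\[
g_{ij}(t)\equiv t-\hbar\,\xi_t(f_{ij})\pmod{\hbar^2}.
\]
Choose a neighbourhood $U$ of $y$ on which $\cB$ is a star algebra, and a lift $\tilde t\in\cB(U)$ of $t$.

On $U\times U_i$, the element $\tilde t\otimes1-1\otimes t$ annihilates $\cK/\hbar\cK=\cP$. Since $\cK$ is flat, we may divide its action by $\hbar$, and obtain a $\C$-linear endomorphism $D_i$ of $\cP$. For a function $h$ on $U\times U_i$ and a section $s$ of $\cP$,
\[
D_i(hs)=hD_i(s)+(\rho_t+\xi_t)(h)\,s,\qquad D_j-D_i=\xi_t(f_{ij}).
\]
Taking $h$ in the ideal of $Z$ shows that $\rho_t+\xi_t$ is tangent to $Z$. As $\xi_t$ is vertical, so is $\rho_t$.

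The $D_i$ are local lifts of the vector field $\rho_t+\xi_t$ to $\cP$. Their differences therefore represent, up to sign, its contraction with the Atiyah class $\at(\cP)$. Restrict this equality to $\{y\}\times X_b$. The contraction with $\xi_t$ vanishes there, because a topologically trivial line bundle on a torus has a holomorphic connection. The contraction with $\rho_t$ is the Kodaira--Spencer class of $\rho_t(y)$. Finally, the cocycle $\xi_t(f_{ij})$ represents $\pm2\pi i\,\iota_{\xi_t}\eta_b$.

For the last assertion, write $\phi|_{X_b}$ as $x\mapsto T_x^*L\otimes L^{-1}$ for a line bundle $L$. Its differential is contraction with $\pm\at(L)=\pm2\pi i\,\theta|_{X_b}$.
\end{proof}

\subsection{The dual period}

\begin{theorem}\label{gaussthm}
Let $\cA$ be any quantisation of an integrable system $(X,\omega)$, with dual $\cB$. Then $\cB$ is symplectic if and only if $\int_{X_b}\Per_0(\cA)^d\ne0$. In that case, decompose the period of $\cA$ by weight as
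\[
\Per(\cA)=a+e^T\alpha+\half e^TQe,
\]
where $a\in\rH^2(B,\bK)$, the entries of $\alpha$ are closed $1$-forms on $B$, and $Q$ is antisymmetric. Then
\begin{equation}\label{gausseq}
\Per(\cB)=a+\half[c_1(K_B)]+\half(\alpha+e^*)^TQ^{-1}(\alpha+e^*).
\end{equation}
\end{theorem}

\begin{proof}
By Lemma \ref{bracketlemma}, functions from $B$ Poisson commute on $Y$. In coordinates adapted to $Y\to B$, the bivector of $\cB$ thus has the block form
\begin{equation}\label{block}
\begin{pmatrix}0&\rho\\-\rho^T&*\end{pmatrix},
\end{equation}
and $\rho$ is invertible over $b$ exactly when $\eta_b$ is non-degenerate. Since there is no $(0,2)$-component, $\int_{X_b}\Per_0(\cA)^d=\int_{X_b}\eta_b^d$. This number is independent of $b$, and the first assertion follows. Assume now that it is non-zero, so that $Q$ is invertible.

We first compute $\Phi^{\rH}$. The vertical tangent bundles of $X$ and $Y$ are both isomorphic to the pullback of $\Omega^1_B$, by $\omega$ and $\rho$ respectively. The Hodge filtration then exhibits the flat bundle $V\otimes\cO_B$ as an extension of $\Omega_B^1$ by $T_B$. Hence $\td(T_B)\td(\Omega^1_B)=1$, which gives
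\[
\td(T_X)=\td(T_Y)=1,\qquad\td(T_B)=e^{-c_1(K_B)/2}.
\]
The normal bundle of $Z\subset Y\times X$ is the pullback of $T_B$. The Riemann--Roch theorem for embeddings \cite{AH} therefore gives
\[
\Phi^{\rH}(\beta)=e^{c_1(K_B)/2}\int_{Z/Y}e^\ell\beta.
\]

Put $\zeta=\alpha+e^*$. The entries of $e$ and $\zeta$ anticommute, so
\[
\ell+\Per(\cA)=a+\half(e+Q^{-1}\zeta)^TQ(e+Q^{-1}\zeta)+\half\zeta^TQ^{-1}\zeta.
\]
For an integral basis $e$, integration along the fibres extracts the coefficient of $e_1\cdots e_{2d}$, up to sign. This operation is unchanged by translating the odd variables $e$. Thus
\[
\Phi^{\rH}(e^{\Per(\cA)})=\pm\Pf(Q)\exp\bigl(a+\half c_1(K_B)+\half\zeta^TQ^{-1}\zeta\bigr),
\]
and Theorem \ref{rulethm} gives \eqref{gausseq}.
\end{proof}

\subsection{The duality theorem}

\begin{theorem}\label{mainthm}
Let $X\to B$ be a polarised integrable system with dual $Y\to B$, and let $\kappa\in\C^\times$. There is a $\C\brh$-linear equivalence
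\[
\Db\bigl(\cW_X^{\kappa\theta}\bigr)\simeq\Db\bigl(\cW_Y^{-\theta^\vee/\kappa+\frac12c_1(K_B)}\sca{-\kappa}\bigr).
\]
Its kernel is a flat deformation of $\cP\otimes L$, for a line bundle $L\in\exp\rH^1(B,\cO_B)$. In particular, it deforms $\cP$ itself when $B$ is Stein.
\end{theorem}

\begin{proof}
Write $\cA$ and $\cA^\vee$ for the two quantisations in the statement, and let $\cB$ be the dual of $\cA$. It is symplectic by Theorem \ref{gaussthm}. We show that it has the same period and the same symplectic form as $\cA^\vee$.

\emph{The period.} We have $\Per(\cA)=[\omega]/\hbar+\kappa[\theta]$. The class $[\omega]$ has weight $1$, so we may write it as $e^T\nu$. In \eqref{gausseq} we then have $a=0$, $\alpha=\nu/\hbar$ and $Q=\kappa\Theta$. The term quadratic in $\nu$ is a multiple of $\hbar^{-2}$, so its class vanishes, because periods have at most simple poles. By \eqref{thetaeq},
\[
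\phi^*\bigl(e^{*T}\Theta^{-1}\nu\bigr)=-[\omega],\qquad\phi^*\bigl(\half e^{*T}\Theta^{-1}e^*\bigr)=-[\theta].
\]
Since $\phi^*$ is an isomorphism on cohomology,
\begin{equation}\label{dualper}
\Per(\cB)=-\frac{[\omega^\vee]}{\kappa\hbar}-\frac{[\theta^\vee]}{\kappa}+\half[c_1(K_B)]=\Per(\cA^\vee).
\end{equation}

\emph{The symplectic form.} Let $\omega'$ be the symplectic form of $\cB$. By Lemma \ref{bracketlemma}, functions on $B$ have the same Hamiltonian fields for $\omega'$ and for $\varepsilon\omega^\vee/\kappa$. These fields span the vertical tangent spaces. The difference $\omega'-\varepsilon\omega^\vee/\kappa$ is thus a closed form annihilating vertical vectors, so is pulled back from $B$. In particular, it is invariant under $[-1]$.

On the other hand, Lemma \ref{canlemma} and the invariance of $\theta$ give $([-1]^*\cA)\sca{-1}\cong\cA$. The kernel $\cP$ is invariant under $[-1]\times[-1]$, so uniqueness in Theorem \ref{abpthm} gives
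\begin{equation}\label{parity}
([-1]^*\cB)\sca{-1}\cong\cB.
\end{equation}
Hence $[-1]^*\omega'=-\omega'$. The same holds for $\omega^\vee$, so the difference is also anti-invariant. We conclude that $\omega'=\varepsilon\omega^\vee/\kappa$.

The sign $\varepsilon$ does not depend on $X$. Take $X$ to be a product of two elliptic curves, fibred over one of them. Then $[\omega^\vee]\ne0$, and \eqref{dualper} shows that $\varepsilon=-1$. Thus in general $\omega'=-\omega^\vee/\kappa$, which is the symplectic form of $\cA^\vee$.

\emph{The equivalence.} By Lemma \ref{twistlemma}, $\cB\cong(\cA^\vee)^c$ for a unique $c$, and $[c]=0$ by \eqref{dualper}. So $c$ is the image of a class in $\rH^1(Y,\cO)$. The quantisation $\cA^\vee$ also satisfies \eqref{parity}, so uniqueness shows that $c$ is invariant under $[-1]$. By averaging, we can choose the class in $\rH^1(Y,\cO)$ to be invariant. It then comes from $\rH^1(B,\cO)$, because $[-1]$ acts as $-1$ on the first direct image of $\cO_Y$. The theorem now follows from Lemma \ref{equivlemma} and Lemma \ref{twistlemma}(3).
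\end{proof}

\subsection{Level zero}

When $\kappa=0$ the dual is not symplectic, but it can be written down directly. The foliation used below is the one which Arinkin \cite{Ar2} used to describe connections with a small parameter on a curve. In view of that work and of \cite{Ar1}, we include this case for completeness and claim no priority for it.

Let $Y^\natural=\mathrm{Hom}(\Lambda,\C^\times)$, a locally constant family of algebraic tori over $B$. Let $q\colon Y^\natural\to Y$ send a character $\chi$ to the line bundle whose sections satisfy $w(p+\lambda)=\chi(\lambda)^{-1}w(p)$. A vector field $\xi$ on $B$ has a horizontal lift $\xi^h$ to $Y^\natural$. It also defines a vertical field $\xi^v$, by $\xi^v(\chi(\lambda))=\lambda(\xi)\chi(\lambda)$. The vertical fields make $q$ a torsor under $T_B$. Define
\[
\cO_\infty=\{h\in(q_*\cO_{Y^\natural})\brh:\ (\xi^v+\hbar\xi^h)h=0\text{ for all }\xi\}.
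\]

\begin{proposition}\label{zeroprop}
The sheaf $\cO_\infty$ is a commutative deformation of $\cO_Y$. If $K_B$ has a square root, then $\cO_\infty$ is the dual of $\cW_X$.
\end{proposition}

\begin{proof}
For coordinate fields $\xi_k$ on $B$, the operators $\xi_k^v+\hbar\xi_k^h$ commute, because the forms $\lambda$ are closed. A local section of $q$ gives fibre coordinates $z_k$ with $\xi_k^v=\partial/\partial z_k$. Solving order by order in $\hbar$, we see that restriction to $z=0$ is an algebra isomorphism $\cO_\infty\to\cO_Y\brh$.

On $Y^\natural\times_BT^*B$, consider microdifferential operators $w$ from $K_B^{1/2}$ to $\cO_B$ depending holomorphically on $\chi$. They form a right $\cW$-module and a left $\cO_{Y^\natural}$-module. Put
\[
D_\xi w=(\hbar\xi)\circ w+\xi^vw,\qquad\lambda\cdot w=\chi(\lambda)e^{-a/\hbar}we^{a/\hbar}\quad\text{for }\lambda=da\in\Lambda.
\]
In symbols, $D_{\xi_k}=\xi_k^v+\hbar\xi_k^h+p_k$. These operators commute with each other and with the actions of $\cW$ and $\cO_\infty$. They also commute with $\Lambda$: conjugation adds $\lambda(\xi)$ to $\hbar\xi$, and differentiating $\chi(\lambda)$ produces the same term.

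The common kernel of the $D_\xi$ in the direct image along $q$ therefore descends to a bimodule $\cK$ on $Y\times_BX$. Restriction to $z=0$ identifies $\cK$ locally with the quotient of $\cO_Y\brh\boxtimes\cW_X$ by the right ideal generated by the elements $b_k\otimes1-1\otimes b_k$. These identifications differ by series of differential operators. As the transition maps are linear over each factor, they are linear over the external product. Hence $\cK$ is a flat coherent $\cO_\infty\boxtimes\cW_X^{\op}$-module.

Its reduction is a line bundle on $Z$ whose restriction to $\{y\}\times X_b$ is the bundle classified by $y$. It is trivial along $p=0$, so it is $\cP$. Uniqueness in Theorem \ref{abpthm} completes the proof.
\end{proof}

\section{Modular equivalences and singular fibres}\label{conssn}

\subsection{The modular group}

Suppose that $\phi$ is an isomorphism, that $\theta=c_1(L)$ for a line bundle $L$, and that $K_B$ has a square root. The last two conditions always hold locally on $B$. For $\epsilon=(\epsilon_1,\epsilon_2)\in\C^\times\times\C$, put
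\[
\cW_\epsilon=\cW_X^{(\epsilon_2/\epsilon_1)\theta}\sca{\epsilon_1},\qquad\text{so that}\quad\Per(\cW_\epsilon)=\frac{[\omega]+\epsilon_2\hbar[\theta]}{\epsilon_1\hbar}.
\]
The next result is an analogue of Rieffel's classification of irrational rotation algebras up to Morita equivalence \cite{Rie}.

\begin{corollary}\label{modcor}
If $\epsilon,\epsilon'\in\C^\times\times\C$ lie in the same orbit of $\SL_2(\Z)$, then $\Db(\cW_\epsilon)\simeq\Db(\cW_{\epsilon'})$.

Conversely, suppose that some fibre $X_b$ is an abelian variety with endomorphism ring $\Z$. Let $E\in\Db(X\times_BX)$ restrict to the kernel of an autoequivalence of $\Db(X_b)$. If the direct image of $E$ in $X\times X$ lifts to $\Db(\cW_{\epsilon'}\boxtimes\cW_\epsilon^{\op})$, then the levels $\epsilon_2/\epsilon_1$ and $\epsilon_2'/\epsilon_1'$ lie in the same orbit of $\SL_2(\Z)$.
\end{corollary}

\begin{proof}
Identify $Y$ with $X$ by $\phi$. Lemma \ref{twistlemma}(3) gives an equivalence for $T(\epsilon)=(\epsilon_1,\epsilon_1+\epsilon_2)$. Together with Theorem \ref{mainthm}, it gives one for $S(\epsilon)=(-\epsilon_2,\epsilon_1)$ when $\epsilon_2\ne0$.

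A word in $S$ and $T^{\pm1}$ may pass through a point $(0,x)$. Such a point is fixed by $T$, so the points just before and after the passage have the form $(\pm x,0)$. The corresponding categories are equivalent by the case $N=-1$ of Lemma \ref{canlemma}. This proves the first statement.

For the converse, restrict to a ball around $b$, and write $\kappa,\kappa'$ for the two levels. Theorem \ref{rulethm} shows that the autoequivalence of $X_b$ takes the line spanned by $e^{\kappa\theta}$ to the line spanned by $e^{\kappa'\theta}$. By \cite{Orl}, the autoequivalences of $X_b$ are generated by shifts, translations, tensoring with line bundles and the Fourier transform. These act on the curve of lines $\C e^{\kappa\theta}$, completed by the line of the point class at $\kappa=\infty$, through the maps $\kappa\mapsto\kappa+n$ for $n\in\Z$ and $\kappa\mapsto-1/\kappa$.
\end{proof}

\begin{remark}
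If $\epsilon_2/\epsilon_1$ is rational, then the orbit of $\epsilon$ contains a point $(x,0)$. By Proposition \ref{zeroprop}, $\cW_\epsilon$ is then derived equivalent to a commutative deformation of $X$.
\end{remark}

\subsection{Singular fibres}

Let $\bar X\to\bar B$ and $\bar Y\to\bar B$ be proper surjections of complex manifolds. Suppose that over the complement $B$ of a proper closed analytic subset, they restrict to a polarised integrable system $X$ and its dual $Y$. Assume that $\omega$ and $\omega^\vee$ extend to symplectic forms. Assume also that $\cP$ extends to an invertible kernel $\bar\cP$ supported on $\bar Y\times_{\bar B}\bar X$.

\begin{corollary}\label{singcor}
Let $\cA$ be a quantisation of $(\bar X,\omega)$ such that $\Per_0(\cA)$ restricts to $\kappa[\theta]$ on the smooth fibres, with $\kappa\ne0$. Then its dual $\cB$ is symplectic on the whole of $\bar Y$, and
\[
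\Per(\cB)=w_2/w_0,\qquad\text{where}\quad w=p_{\bar Y*}\bigl(v(\bar\cP)\,e^{\Per(\cA)}\bigr).
\]
If $\cA|_X\cong\cW_X^{\kappa\theta}$, then $\cB$ is, up to equivalence of algebroids, the unique quantisation with this period and with symplectic form $-\omega^\vee/\kappa$.
\end{corollary}

\begin{proof}
By uniqueness, $\cB|_Y$ is the dual of $\cA|_X$. The top exterior power of the bivector \eqref{block} depends only on $\rho$. By Lemma \ref{bracketlemma}, it is a non-zero constant multiple of the top power of $(\omega^\vee)^{-1}$ on $Y$. By density the same holds on $\bar Y$, so $\cB$ is symplectic.

The scalar $w_0$ can be computed over $B$, where it is $\pm\Pf(Q)\ne0$. Theorem \ref{rulethm} then gives the period. Under the last hypothesis, the proof of Theorem \ref{mainthm} identifies the symplectic form on $Y$, and hence on $\bar Y$. Uniqueness follows from Lemma \ref{twistlemma}.
\end{proof}

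\begin{remark}
The assumptions of this subsection concern only the classical geometry. By Arinkin's autoduality theorem \cite{Ar3}, they hold for the degree zero compactified Jacobians of the integral curves in a complete linear system on a K3 surface, and for those of integral spectral curves.
\end{remark}

\end{document}
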